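\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\prim}{prim}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
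\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}

\title[Harris' conjecture for reduced components]{Harris' conjecture for reduced components of the Noether--Lefschetz locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\geq 5$ we prove that the Noether--Lefschetz locus of surfaces of degree $d$ in $\Ps^3$ has only finitely many reduced special components. This was known for $d\leq 7$ by work of Voisin, who also showed that for suitable large $d$ there are infinitely many special components.

It follows that all but finitely many of the components in Voisin's example are nowhere reduced, and that a conjecture of Movasati on a pencil of smooth special Hodge loci is false, as is its analogue in any other degree.
\end{abstract}
\maketitle

\section{Introduction}\label{secIntro}
Let $d\geq 5$ be an integer, let $S=\C[x_0,\dots,x_3]$ and let $U\subset S_d$ be the open set of forms $f$ for which the surface $X_f=V(f)\subset \Ps^3$ is smooth. These surfaces have geometric genus $p_g=\binom{d-1}{3}$. The Noether--Lefschetz locus $\NL_d\subset U$ consists of the $f$ such that $X_f$ has Picard number at least two. Given a nonzero Hodge class $\gamma\in H^2(X_f,\Q)_{\prim}$, we write $\NL(\gamma)$ for the germ at $f$ of the analytic scheme on which the flat extension of $\gamma$ has type $(1,1)$. It is cut out by $p_g$ periods, so every irreducible component of $\NL_d$ has codimension at most $p_g$. The components of codimension $p_g$ are called general. They are infinite in number and their union is dense \cite{CHM}. The other components are called \emph{special}.

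\begin{conjecture}[{Harris, see \cite[p.~301]{Green}}]\label{conHarris}
The locus $\NL_d$ has only finitely many special components.
\end{conjecture}

For $d=5$ this follows from the classification of the components of small codimension by Green and Voisin \cite{Green,VoiSmall}. For $d=6,7$ Voisin \cite{VoiSixSeven} proved that there are only finitely many \emph{reduced} special components, and Adhihetty \cite{Adh} has recently removed the reducedness hypothesis for $d=6$. In general the conjecture is false: Voisin \cite{VoiCounter} found infinitely many special components when $d$ is large and divisible by $4$. For arbitrary $d$, Baldi, Klingler and Ullmo \cite{BKU} proved that the union of the special components is not Zariski dense. Dan \cite{Dan} showed that if components are distinguished by their scheme structure, then there are infinitely many nonreduced special ones for every $d\geq 6$.

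These results leave open whether Voisin's finiteness theorem for reduced components extends beyond degree $7$. On the basis of computations at the Fermat surface, Movasati \cite{MovSpecial,MovOctic} conjectured that it already fails for $d=8$. We show that it holds in every degree.

We call an irreducible closed subvariety $M\subset U$ a \emph{reduced Hodge locus} if there are a point $f\in M$ and a nonzero primitive Hodge class $\gamma$ on $X_f$ such that the scheme $\NL(\gamma)$ is smooth and is a branch of $M$ at $f$. We call $M$ \emph{special} if $\codim_U M<p_g$. A reduced analytic scheme is smooth on a dense open set, so every generically reduced component of $\NL_d$ is a reduced Hodge locus. Note that we ask for reducedness for one class $\gamma$ only, and that $M$ is not required to be maximal in $\NL_d$.

\begin{theorem}\label{thmMain}
For every $d\geq 5$ there are only finitely many special reduced Hodge loci in $U$. In particular, $\NL_d$ has only finitely many generically reduced special components.
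\end{theorem}

Hence Conjecture~\ref{conHarris} can fail only through nonreduced components. Applied to \cite{VoiCounter}, this gives the following.

\begin{corollary}\label{corVoisin}
Let $d$ be sufficiently large and divisible by $4$. Then $\NL_d$ has infinitely many special irreducible components $M$ with the following property: whenever a branch of $M$ is a component of some $\NL(\gamma)$, the scheme $\NL(\gamma)$ is nonreduced along the whole branch.
\end{corollary}

Movasati considers a line $C_1$ and a disjoint complete intersection curve $C_2$ of type $(3,3)$ on the Fermat octic, where $p_g=35$. He conjectures that the Hodge loci of the classes $[C_1]+r[C_2]$, with $r\in \Q^*$, are smooth, pairwise distinct and of codimension $31$ \cite[Conjecture 1]{MovOctic}. No such family exists, on any surface of any degree.

\begin{corollary}\label{corPencil}
Let $f\in U$. As $\gamma$ runs over the nonzero primitive Hodge classes on $X_f$, only finitely many distinct germs $\NL(\gamma)$ are smooth of codimension less than $p_g$. In particular, \cite[Conjecture 1]{MovOctic} is false.
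\end{corollary}

We now describe the proof. To a Hodge class $\gamma$ one attaches an ideal $I\subset S$ such that $S/I$ is Artinian Gorenstein of socle degree $2d-4$. The tangent space of $\NL(\gamma)$ is $I_d$, and its codimension is less than $p_g$ exactly when $I_{d-4}\neq 0$. Our first step shows that reducedness forces a Lefschetz property on $S/I$.

\begin{theorem}\label{thmLefIntro}
Suppose that $\NL(\gamma)$ is smooth. Then at a general point of $\NL(\gamma)$ multiplication by a general quartic form is an isomorphism $(S/I)_{d-4}\to (S/I)_d$.
\end{theorem}

The reason is that the dual of the cokernel of this map is the tangent space of an abelian subvariety of the Jacobian of a quartic section of $X_f$, and this Jacobian is simple.

The second step is algebraic. We show that if $S_{d-4}=H^{2,0}$ is split in two in a way that is compatible with multiplication by $I_d$, then one of the summands has square zero in the Jacobian ring. Consequently, over any family containing a reduced Hodge locus, the primitive cohomology has one distinguished irreducible summand $P$, which does not occur in any tensor power of its complement $N$. Splittings of the infinitesimal variation of Hodge structure also play a role in \cite{Adh}, where they are excluded for $d=5,6$ by a dimension count.

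Finally, if there were infinitely many special reduced Hodge loci, then one of them would move in a family of Hodge loci of complex classes. The leading Taylor coefficient of the $P$-component of this family would be a morphism from a tensor power of $N$ to $P$. So this component vanishes, and the Lefschetz property then shows that the locus does not move.

Section~\ref{secPrelim} collects the facts on Jacobian rings and variations of Hodge structure that we need. Section~\ref{secIdeal} contains the algebraic results on the ideal $I$. Theorem~\ref{thmLefIntro} is proved in Section~\ref{secQuartic}, and the summand $P$ is constructed in Section~\ref{secMono}. In Section~\ref{secHarris} we prove Theorem~\ref{thmMain} and its corollaries.

\section{Preliminaries}\label{secPrelim}

\subsection{Jacobian rings}
Fix $f\in U$. Let $J$ be the ideal generated by the partial derivatives of $f$ and let $R=S/J$. Then $R_j=S_j$ for $j\leq d-2$. By Macaulay's theorem $R$ is Artinian Gorenstein of socle degree $4d-8$. We choose an isomorphism $\res:R_{4d-8}\to \C$, so that $(u,v)\mapsto \res(uv)$ is a perfect pairing between $R_j$ and $R_{4d-8-j}$. In particular,
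\begin{equation}\label{eqSocle}
u\in R_e,\quad uS_j=0,\quad 0\leq j\leq 4d-8-e \qquad\Longrightarrow\qquad u=0.
\end{equation}
For subspaces $V,W$ we write $VW$ for the span of all products. Products are taken in $R$ unless we say otherwise.

The next lemma is a form of the symmetrizer lemma of Donagi and Green \cite{DG}.

\begin{lemma}\label{lemSym}
Let $n,e\geq 1$.
\begin{enumerate}
\item Let $\beta$ be a bilinear map from $S_n\times S_e$ to a vector space, such that $\beta(\ell' m,\ell m')=\beta(\ell m,\ell' m')$ for all $\ell,\ell'\in S_1$, $m\in S_{n-1}$ and $m'\in S_{e-1}$. Then $\beta$ factors through the multiplication $S_n\otimes S_e\to S_{n+e}$.
\item Let $0\leq j\leq 3d-7$ and let $\varphi:S_n\to R_j$ be a linear map such that
\begin{equation}\label{eqSym}
\ell\varphi(\ell' m)=\ell'\varphi(\ell m)\qquad\mbox{for all }\ell,\ell'\in S_1,\ m\in S_{n-1}.
\end{equation}
Then $\varphi$ is multiplication by a unique element of $R_{j-n}$. In particular, $\varphi=0$ if $j<n$.
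\end{enumerate}
\end{lemma}
\begin{proof}
Two pairs of monomials of degrees $(n,e)$ with the same product are connected by a sequence of exchanges of one variable. This proves (1).

For (2) put $e=4d-8-j$, so that $e\geq d-1$. By (1) there is a linear form $\lambda$ on $S_{n+e}$ with $\res(\varphi(h)h')=\lambda(hh')$ for $h\in S_n$ and $h'\in S_e$. It vanishes on $S_nJ_e$, which equals $J_{n+e}$ because $J$ is generated in degree $d-1$. Hence $\lambda=\res(\eta\,\cdot\,)$ for some $\eta\in R_{j-n}$, and $\varphi(h)=\eta h$. Uniqueness follows from \eqref{eqSocle}.
\end{proof}

We also need the following bound, which is in the spirit of the regularity estimates of \cite{EHU}.

\begin{lemma}\label{lemReg}
Let $W\subset S_d$ be base point free and let $s\in S_4$ be a nonzero form such that $W+sS_{d-4}=S_d$. Then $WS_{d-3}=S_{2d-3}$ in $S$.
\end{lemma}
\begin{proof}
Let $\mathfrak a\subset S$ be the ideal generated by $W$. The $S$-module $S/(s)$ has regularity $3$, so its truncation in degrees at least $d$ has a linear resolution \cite{EG}. Therefore the kernel of the surjection $W\otimes S(-d)\to (S/(s))_{\geq d}$ is generated in degrees at most $d+1$. The image of this kernel in $S$ is $\mathfrak a\cap (s)=s\cdot(\mathfrak a:s)$. So the ideal $\mathfrak a:s$ is generated in degrees at most $d-3$.

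Since $S_d=W+sS_{d-4}$, we have $S_d\cdot(\mathfrak a:s)\subset \mathfrak a$. Hence $\mathfrak a:s$ and $\mathfrak a$ agree in all degrees at least $2d-3$. In other words, multiplication by $s$ is injective on $(S/\mathfrak a)_{\geq 2d-3}$. This module has finite length, so it is zero.
\end{proof}

\subsection{Variations of Hodge structure}
Let $\bH$ be the local system on $U$ with fibres $H^2(X_f,\C)_{\prim}$, and let $Q$ be the cup product on it. Let $(\cH,\nabla)$ be the associated algebraic vector bundle with its Gauss--Manin connection, and let $F^\bullet$ be the Hodge filtration. We use the same symbols for their pullbacks to other varieties. Write $\Omega=\sum_i (-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_3$.

\begin{theorem}[{Griffiths \cite{Gri}, Carlson--Griffiths \cite{CG}}]\label{thmGriffiths}
For $q=0,1,2$ the map $h\mapsto \Res(h\Omega/f^{q+1})$ induces an isomorphism $R_{(q+1)d-4}\to \Gr_F^{2-q}\cH_f$. Under these isomorphisms, and up to nonzero constants, the derivative $\overline\nabla_\theta:\Gr_F^{2-q}\to \Gr_F^{1-q}$ in the direction $\theta\in S_d=T_fU$ is multiplication by $\theta$, and the pairing induced by $Q$ between $\Gr_F^{2-q}$ and $\Gr_F^{q}$ is $(u,v)\mapsto \res(uv)$.
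\end{theorem}

By a \emph{subvariation} we mean a complex local subsystem each fibre of which is the sum of its intersections with the Hodge components. It need not be defined over the real numbers.

\begin{theorem}[{Deligne \cite[1.12 and 1.13]{Del}, Schmid \cite[Theorem 7.22]{Sch}}]\label{thmDeligne}
Let $\mathbf V$ be the complex local system of a polarizable variation of integral Hodge structure on a smooth connected quasi-projective variety.
\begin{enumerate}
\item $\mathbf V$ is a direct sum of subvariations that are irreducible as local systems.
\item The Hodge components of a global flat section of $\mathbf V$ are flat.
\end{enumerate}
\end{theorem}

\section{The ideal of a Hodge class}\label{secIdeal}
The following construction is standard in the study of Hodge loci \cite{VoiSmall,Otw}. See \cite[Section 3]{Klo} for an account of it, including the description of the tangent space. We need it for complex classes as well as for rational ones.

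\begin{construction}\label{conIdeal}
Let $f\in U$ and let $\gamma\in R_{2d-4}$ be nonzero. Put
\[ I=I(\gamma)=\{h\in S\colon h\gamma=0\mbox{ in }R\}.\]
Then $J\subset I$. For $0\leq j\leq 2d-4$ the space $I_j/J_j$ is the orthogonal complement of $\gamma R_{2d-4-j}$ in $R_j$. Hence $(h,h')\mapsto \res(\gamma hh')$ is a perfect pairing between $(S/I)_j$ and $(S/I)_{2d-4-j}$, and $S/I$ is Artinian Gorenstein of socle degree $2d-4$.
\end{construction}

Taking $j=d$ and $j=d-1$ we find
\begin{equation}\label{eqCodim}
\codim_{S_d} I_d=p_g-\dim I_{d-4}
\end{equation}
and
\begin{equation}\label{eqBig}
\dim I_{d-1}\geq \dim S_{d-1}-\dim S_{d-3}=d^2>\dim J_{d-1}.
\end{equation}

\subsection{Tangent spaces}
\begin{notation}
Let $E$ be the complement of $F^2\cH$ in the total space of $F^1\cH$, and let $p:E\to U$ be the projection. For a point $z=(f,\gamma)$ of $E$ we also write $\gamma$ for its image in $\Gr_F^1=R_{2d-4}$, and we write $I(z)$ for the ideal of this image. Let $\tau$ be the tautological section of $\cH$ over $E$ and let
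\[\nu=\nabla\tau:TE\to \cH.\]
This is a morphism of algebraic vector bundles. In a local flat trivialization $\tau$ is a holomorphic map to a fixed vector space, and $\nu$ is its differential.
\end{notation}

If $\gamma$ is a Hodge class, then $p$ identifies the local fibre of $\tau$ through $(f,\gamma)$ with $\NL(\gamma)$.

\begin{lemma}\label{lemTangent}
Let $z=(f,\gamma)\in E$. Then $dp$ maps $\ker \nu_z$ isomorphically onto $I(z)_d$. The image of $\nu_z$ is $Q$-orthogonal to $I(z)_{d-4}\subset S_{d-4}=F^2\cH_f$.
\end{lemma}
\begin{proof}
On $\ker dp=F^1\cH_f$ the map $\nu_z$ is the inclusion. If $dp(v)=\theta$, then by Theorem~\ref{thmGriffiths} the class of $\nu_z(v)$ modulo $F^1$ is a fixed nonzero multiple of $\theta\gamma$. This gives the first statement. For $\omega\in I(z)_{d-4}$ the number $Q(\nu_z(v),\omega)$ is a multiple of $\res(\theta\gamma\omega)=0$.
\end{proof}

\begin{definition}
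A \emph{leaf} is a smooth irreducible locally closed algebraic subvariety $L\subset E$ such that for every $z=(f,\gamma)\in L$ the class $\gamma$ is integral and $T_zL=\ker\nu_z$. It is \emph{special} if $\dim U-\dim L<p_g$.
\end{definition}

Nonempty open subsets of leaves are leaves. By \eqref{eqCodim}, a leaf $L$ is special if and only if $I(z)_{d-4}\neq 0$ for one, and hence for every, $z\in L$.

\begin{lemma}\label{lemLeaf}
Let $\gamma$ be a nonzero integral primitive Hodge class on $X_f$ such that $\NL(\gamma)$ is smooth. Then $(f,\gamma)$ lies on a leaf $L$, and $\NL(\gamma)$ is a branch of the closure of $p(L)$. In particular, every reduced Hodge locus is the closure of the image of a leaf of the same dimension.
\end{lemma}
\begin{proof}
The integral Hodge classes with the same self-intersection as $\gamma$ form an algebraic subset of $E$ which is finite over $U$ \cite[Theorem 1.1]{CDK}. Near $(f,\gamma)$ this set is the graph of the flat extension of $\gamma$ over $\NL(\gamma)$. Let $L_0$ be its irreducible component through $(f,\gamma)$. At every smooth point $z$ of $L_0$ we have $T_zL_0\subset \ker \nu_z$. By assumption $(f,\gamma)$ is a smooth point at which equality holds. By semicontinuity, equality holds on a Zariski open neighbourhood $L$ of this point in $L_0$.
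\end{proof}

\subsection{Splittings}
In the rest of this section $\gamma\in R_{2d-4}$ is an arbitrary nonzero element and $I=I(\gamma)$.

\begin{lemma}\label{lemSquare}
If $\rho,\rho'\in R_{d-3}$ are both annihilated by $I_{d-1}$, then $\rho\rho'=0$.
\end{lemma}
\begin{proof}
For $h\in S_{2d-4}$ the element $\rho h\in R_{3d-7}$ is orthogonal to $I_{d-1}/J_{d-1}$, so it lies in $\gamma R_{d-3}$. Choose a linear map $\varphi:S_{2d-4}\to S_{d-3}$ with
\[ \rho h=\gamma\varphi(h).\]
For $\ell,\ell'\in S_1$ and $m\in S_{2d-5}$ we then have $\ell\varphi(\ell' m)-\ell'\varphi(\ell m)\in I_{d-2}$. From $S_1I_{d-2}\subset I_{d-1}$ and \eqref{eqSocle} we get $\rho' I_{d-2}=0$. Hence the map $\rho'\varphi:S_{2d-4}\to R_{2d-6}$ satisfies \eqref{eqSym}. It lowers the degree, so it is zero by Lemma~\ref{lemSym}(2). Thus $\rho\rho' h=\gamma\rho'\varphi(h)=0$ for all $h\in S_{2d-4}$. These products have degree $4d-10$, so $\rho\rho'=0$ by \eqref{eqSocle}.
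\end{proof}

\begin{proposition}\label{prpSplit}
Let $S_{d-4}=A_1\oplus A_2$ be a decomposition such that $I_dA_1\cap I_dA_2=0$ in $R_{2d-4}$. Then there is an $i\in\{1,2\}$ such that
\[ A_iA_i=0\qquad\mbox{and}\qquad I_{d-1}A_i=0.\]
\end{proposition}
\begin{proof}
Put $t=d-4$. For $a\in S_t$ write $a=a_1+a_2$ with $a_i\in A_i$. Let $\mathfrak r\subset R$ be the ideal generated by the elements of $R_{d-3}$ that are annihilated by $I_{d-1}$. Then $I_{d-1}\mathfrak r=0$, and $\mathfrak r^2=0$ by Lemma~\ref{lemSquare}.

For $\ell,\ell'\in S_1$ and $m\in S_{t-1}$ consider
\[ \rho=\ell\,(\ell' m)_1-\ell'\,(\ell m)_1=\ell'\,(\ell m)_2-\ell\,(\ell' m)_2.\]
This element lies in $S_1A_1\cap S_1A_2$. Hence $I_{d-1}\rho\subset I_dA_1\cap I_dA_2=0$, that is, $\rho\in \mathfrak r$. It follows that the bilinear map $S_t\times S_t\to R/\mathfrak r$ given by $(a,b)\mapsto a_1b$ satisfies the hypothesis of Lemma~\ref{lemSym}(1). In particular it is symmetric. Taking $a\in A_1$ and $b\in A_2$ we obtain
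\begin{equation}\label{eqMixed}
A_1A_2\subset \mathfrak r.
\end{equation}

Now consider the symmetric trilinear map $\epsilon:S_t\times S_t\times S_t\to R_{3t}$ defined by
\begin{align*}
\epsilon(a,b,c)&=a_1b_1c_1+a_2b_1c_1+a_1b_2c_1+a_1b_1c_2\\
&=ab_1c_1+a_1(b_2c_1+b_1c_2).
\end{align*}
With $\rho$ as above, \eqref{eqMixed} gives
\[ \ell\,\epsilon(\ell' m,b,c)-\ell'\,\epsilon(\ell m,b,c)=\rho\,(b_2c_1+b_1c_2)\in \mathfrak r^2=0.\]
So $\epsilon$ satisfies \eqref{eqSym} in each of its arguments. Since $3t\leq 3d-7$, Lemma~\ref{lemSym}(2) yields a bilinear map $\eta:S_t\times S_t\to R_{2t}$ with $\epsilon(a,b,c)=a\,\eta(b,c)$. By \eqref{eqSocle}, the map $\eta$ again satisfies \eqref{eqSym} in each argument. Repeating this step twice we find a constant $\kappa\in \C$ such that
\[ \epsilon(a,b,c)=\kappa\, abc\qquad\mbox{for all }a,b,c\in S_t.\]
For $a,b\in A_1$ we have $\epsilon(a,b,c)=abc$, and for $a,b\in A_2$ we have $\epsilon(a,b,c)=0$. By \eqref{eqSocle} we conclude that $A_1A_1=0$ if $\kappa\neq 1$, and that $A_2A_2=0$ if $\kappa\neq 0$.

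Choose $i$ with $A_iA_i=0$. Then $A_iS_t=A_1A_2\subset \mathfrak r$, so $I_{d-1}A_iS_t=0$. A last application of \eqref{eqSocle} gives $I_{d-1}A_i=0$.
\end{proof}

\subsection{Classes of Lefschetz type}
\begin{definition}
We say that $\gamma$ is \emph{of Lefschetz type} if there is a nonzero $s\in S_4$ such that $I_d+sS_{d-4}=S_d$.
\end{definition}
The spaces $(S/I)_{d-4}$ and $(S/I)_d$ have the same dimension, so this means that multiplication by $s$ is an isomorphism between them.

\begin{lemma}\label{lemLef}
Suppose that $\gamma$ is of Lefschetz type.
\begin{enumerate}
\item If $u\in R_e$ with $e\leq d-1$ satisfies $I_du=0$, then $u=0$.
\item Let $T$ be a subspace with $I_d\subset T\subset S_d$. If $a\in S_{d-4}$ satisfies $TTa=0$, then $Ta=I_da$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $I_d$ contains $J_d$, so it is base point free. Lemma~\ref{lemReg} shows that $I_dS_j=S_{d+j}$ for $j\geq d-3$. In the situation of (1) we get $uS_{2d-3}=0$, and therefore $u=0$ by \eqref{eqSocle}.

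For (2), let $\theta\in T$ and write $\theta=\theta_0+s\omega$ with $\theta_0\in I_d$ and $\omega\in S_{d-4}$. Then $s\omega\in T$, and it suffices to show that $s\omega a=0$. Every $g\in S_d$ can be written as $\theta_1+s\omega_1$ with $\theta_1\in I_d$, and then
\[ \omega g=\theta_1\omega+(s\omega)\omega_1.\]
Hence $\omega S_d\subset TS_{d-4}$, and so
\[ s\omega S_{2d-4}\subset \omega S_{2d}=\omega S_dI_d\subset TTS_{d-4}.\]
The right hand side annihilates $a$. Thus $s\omega a\in R_{2d-4}$ is annihilated by $S_{2d-4}$, and it vanishes by \eqref{eqSocle}.
\end{proof}

\section{Restriction to a quartic surface}\label{secQuartic}
By Lemma~\ref{lemLeaf}, the following result implies Theorem~\ref{thmLefIntro}.

\begin{theorem}\label{thmLef}
Let $L$ be a leaf. Then $\gamma$ is of Lefschetz type for all $(f,\gamma)$ in a dense Zariski open subset of $L$.
\end{theorem}
\begin{proof}
The spaces $I(z)_d$ form a vector bundle on $L$. So the condition is open, and it suffices to find one point where it holds.

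By the Lefschetz $(1,1)$-theorem every point of $L$ is the Chern class of a line bundle. The relative Picard scheme of the family of surfaces over $L$ is a countable union of schemes of finite type. Hence, after replacing $L$ by a connected \'etale cover of a dense open subset, we may assume that there is a line bundle $\cL$ on this family such that $c_1(\cL_z)=\gamma_z$ for every $z\in L$. Here $(f_z,\gamma_z)$ denotes the image of $z$ in $E$. We still have $T_zL=I(z)_d$.

\smallskip\noindent\emph{Step 1: a family of surfaces through a fixed curve.}
On a smooth projective surface with first Betti number zero, a very general member of a very ample linear system has simple Jacobian \cite{CvdG}. Apply this to $\cO(4)$ on one surface of the family. We obtain a form $s\in S_4$ such that $C_z=V(f_z,s)$ is a smooth curve with simple Jacobian for one $z\in L$. The same then holds for all $z$ outside a countable union of proper closed subsets.

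Consider the morphism
\[ r:L\to S_d/sS_{d-4},\qquad z\mapsto f_z\bmod s.\]
By generic smoothness we may shrink $L$ so that $r$ is a smooth morphism onto a smooth locally closed subvariety $B$. Choose $z\in L$ such that $C=C_z$ is smooth with simple Jacobian, and let $\Phi$ be the connected component through $z$ of the fibre of $r$. For every $y\in \Phi$ we have $C_y=C$ and
\[ T_y\Phi=I(y)_d\cap sS_{d-4}.\]
Moreover, the space
\[ \Sigma=I(y)_d+sS_{d-4}\]
does not depend on $y\in \Phi$, because it is the preimage of $T_{r(z)}B$. We will show that $\Sigma=S_d$.

For $g\in S_d$ let $\eta_g\in H^0(C,K_C)$ be the double residue of $g\Omega/(sf_y)$. This form is independent of $y\in \Phi$, and $g\mapsto \eta_g$ identifies $H^0(C,K_C)$ with $S_d/(sS_{d-4}+\C f_z)$. So the Lie algebra of $\Jac(C)$ is the space of linear forms on $S_d$ that vanish on $sS_{d-4}+\C f_z$. The space $\Sigma$ contains the degree $d$ part of the Jacobian ideal of $f_z$. Hence it contains $f_z$, and it contains forms that do not vanish on $C$. Its annihilator $\Sigma^\perp\subset S_d^*$ is therefore a \emph{proper} subspace of this Lie algebra.

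\smallskip\noindent\emph{Step 2: the derivative of the restriction map.}
Since $\gamma_y$ is primitive, $\cL_y|_C$ has degree zero. This defines a morphism
\[ \alpha:\Phi\to \Jac(C),\qquad y\mapsto \cL_y|_C.\]
Fix $y\in \Phi$ and write $(f,\gamma)=(f_y,\gamma_y)$. We claim that there is a constant $c\neq 0$ such that
\begin{equation}\label{eqAJ}
\langle d\alpha_y(s\omega),\eta_g\rangle=c\cdot\res(\gamma\omega g)\qquad\mbox{for all }s\omega\in T_y\Phi,\ g\in S_d.
\end{equation}

Take a small holomorphic disc in $\Phi$ centred at $y$, with equations $f_t=f+ts\omega+O(t^2)$, and write $X_t$ for the corresponding surfaces. Write $\cL_t=\cO(D_t)$, where $D_t$ is the difference of two holomorphic families of smooth curves meeting $C$ transversally. Choose a continuous family of $1$-chains $\delta_t$ on $C$ with $\partial\delta_t=D_t\cap C$. Remove from $D_t$ its intersection with a small tubular neighbourhood of $C$, and close up the result with the circle bundle over $\delta_t$. This gives a continuous family of $2$-cycles $\Gamma_t$ in $X_t\setminus C$, with $\Gamma_t$ homologous to $D_t$ in $X_t$.

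The holomorphic $2$-form $\psi_t=\Res_{X_t}(g\Omega/(sf_t))$ on $X_t\setminus C$ has a logarithmic pole along $C$ with residue $\pm\eta_g$, and it restricts to zero on the complex curve $D_t$. Letting the radius of the neighbourhood tend to zero we find
\[ \pm 2\pi i\int_{\delta_t}\eta_g=\int_{\Gamma_t}\psi_t=\frac{1}{2\pi i}\int_{\Theta}\frac{g\Omega}{sf_t}.\]
Here $\Theta\subset \Ps^3\setminus V(sf)$ is a tube over $\Gamma_0$, and $t$ is small. The derivative of $\int_{\delta_t}\eta_g$ at $t=0$ is the left hand side of \eqref{eqAJ}. The derivative of the last expression is
\[ -\frac{1}{2\pi i}\int_\Theta \frac{g\omega\Omega}{f^2}.\]
The integrand no longer has a pole along $V(s)$. So this number depends only on the class of $\Gamma_0$ in $X_f$, and it equals $\pm Q(\gamma,\Res(g\omega\Omega/f^2))$. Both arguments of $Q$ lie in $F^1$, and \eqref{eqAJ} follows from Theorem~\ref{thmGriffiths}.

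\smallskip\noindent\emph{Step 3: an abelian subvariety.}
By Construction~\ref{conIdeal}, the linear forms on $S_d$ vanishing on $I(y)_d$ are exactly the forms $g\mapsto\res(\gamma\omega g)$ with $\omega\in S_{d-4}$. Such a form vanishes on $sS_{d-4}$ if and only if $s\omega\in I(y)_d$. So \eqref{eqAJ} shows that the image of $d\alpha_y$ equals $\Sigma^\perp$, for every $y\in \Phi$.

Let $W\subset \Jac(C)$ be the Zariski closure of $\alpha(\Phi)$. Its tangent space at a general point is $\Sigma^\perp$. Hence the invariant vector fields in $\Sigma^\perp$ are tangent to $W$, and their flows preserve $W$. The stabilizer of $W$ under translation is therefore an algebraic subgroup of $\Jac(C)$ with Lie algebra $\Sigma^\perp$. As $\Jac(C)$ is simple and $\Sigma^\perp$ is a proper subspace, we conclude that $\Sigma^\perp=0$.
\end{proof}

\begin{remark}
Geometrically, the surfaces in a reduced Hodge locus cut out a dense subset of the linear system $|\cO(d)|$ on a general quartic surface. Step 2 uses Carlson's description of extensions of mixed Hodge structures by abelian integrals \cite{Car}. The duality in Step 3 between the image of $d\alpha$ and the cokernel of $dr$ is an instance of a known principle, namely that objects on a Fano threefold restrict to Lagrangian families on an anticanonical K3 surface, cf.~\cite{DM}.
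\end{remark}

\section{Monodromy}\label{secMono}
In this section $Z$ is a smooth connected quasi-projective variety with a morphism to $U$. We fix a point $z\in Z$ lying over $f\in U$, and we denote by $T\subset S_d$ the image of $T_zZ$. For a subvariation $W$ of $\bH$ on $Z$ we regard the Hodge components of $W_z$ as subspaces
\[ W^{2,0}\subset S_{d-4},\qquad W^{1,1}\subset R_{2d-4},\qquad W^{0,2}\subset R_{3d-4}.\]
By Theorem~\ref{thmGriffiths} we have $TW^{2,0}\subset W^{1,1}$ and $TW^{1,1}\subset W^{0,2}$.

\begin{proposition}\label{prpMain}
Let $\gamma\in R_{2d-4}$ be a nonzero element of Lefschetz type, let $I=I(\gamma)$, and suppose that $I_d\subset T$. Then on $Z$ there is a $Q$-orthogonal decomposition into subvariations
\[ \bH=P\oplus N,\]
with $P$ irreducible as a local system, such that the following hold.
\begin{enumerate}
\item $N^{2,0}N^{2,0}=0$ and $I_{d-1}N^{2,0}=0$, whereas $I_{d-1}P^{2,0}\neq 0$.
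\item $I_{d-4}\cap N^{2,0}=0$.
\item For $n\geq 0$, every morphism of local systems $N^{\otimes n}\to P$ is zero.
\item Every local subsystem of $\bH$ either contains $P$ or is contained in $N$.
\item If $\gamma\in N^{1,1}$, then $T=I_d$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eqBig} we can choose $g\in I_{d-1}\setminus J_{d-1}$, and then $gS_{d-4}\neq 0$ by \eqref{eqSocle}. Decompose $\bH$ as in Theorem~\ref{thmDeligne}(1). Let $P$ be a summand with $gP^{2,0}\neq 0$, and let $W$ be any subvariation complementary to $P$, for example the sum of the other summands. As $I_d\subset T$, Proposition~\ref{prpSplit} applies to $S_{d-4}=P^{2,0}\oplus W^{2,0}$. Its conclusion fails for $P^{2,0}$, so
\begin{equation}\label{eqComplement}
W^{2,0}W^{2,0}=0\qquad\mbox{and}\qquad I_{d-1}W^{2,0}=0.
\end{equation}

We next show that $Q$ is nondegenerate on $P$. By Lemma~\ref{lemLef}(1) there is a $\theta\in I_d$ with $g\theta\neq 0$. Hence there are $\ell\in S_1$ and $a,a'\in S_{d-4}$ with $\res(\ell g\theta aa')\neq 0$. Since $gW^{2,0}=0$, we may take $a,a'\in P^{2,0}$. Both $\ell g$ and $\theta$ lie in $T$, so $\ell g\theta a\in P^{0,2}$. Thus $Q$ is nonzero on $P$, and it is nondegenerate because $P$ is irreducible.

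We define $N$ to be the $Q$-orthogonal complement of $P$. It is a subvariation complementary to $P$, and \eqref{eqComplement} with $W=N$ gives (1). Note that $\res$ induces a perfect pairing between $N^{2,0}$ and $N^{0,2}$.

\smallskip
(2) Let $\omega\in I_{d-4}\cap N^{2,0}$. We have $S_d=S_4S_{d-4}$, $\omega N^{2,0}=0$ and $S_4\omega\subset I_d\subset T$. Therefore
\[ I_d\,\omega\subset S_d\,\omega=(S_4\omega)P^{2,0}\subset P^{1,1}.\]
On the other hand $I_d\,\omega\subset N^{1,1}$. So $I_d\,\omega=0$, and $\omega=0$ by Lemma~\ref{lemLef}(1).

\smallskip
(3) By \eqref{eqSocle} there is an $\ell\in S_1$ such that $\xi=\ell g\in T$ satisfies $\xi P^{2,0}\neq 0$. We have $\xi N^{2,0}=0$. Hence $\xi N^{1,1}\subset N^{0,2}$ is orthogonal to $N^{2,0}$, so it is zero as well. Choose $v\in T_zZ$ lying over $\xi$. Then $\overline\nabla_v$ is zero on $\Gr_F N_z$, and hence on $\Gr_F(N_z^{\otimes n})$, but it is not zero on $\Gr_FP_z$.

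Suppose that $\varphi:N^{\otimes n}\to P$ is a nonzero morphism. It is a flat section of the subvariation $\Hom(N^{\otimes n},P)$ of $\Hom(\bH^{\otimes n},\bH)$. By Theorem~\ref{thmDeligne}(2) we may replace $\varphi$ by one of its nonzero Hodge components. Since $P$ is irreducible, $\varphi$ is surjective. Being of pure type, it induces a surjection $\Gr_F(N_z^{\otimes n})\to \Gr_FP_z$, possibly with a shift of degrees. Being flat, it commutes with $\overline\nabla_v$. This is a contradiction.

\smallskip
(4) A local subsystem $V$ which is not contained in $N$ projects onto $P$. By semisimplicity this projection has a section $P\to V$. By semisimplicity and (3) with $n=1$, there is no nonzero morphism $P\to N$. So the section is the inclusion of $P$ in $\bH$, and $P\subset V$.

\smallskip
(5) The space $TTN^{2,0}\subset N^{0,2}$ is orthogonal to $N^{2,0}$ by (1), so it is zero. Lemma~\ref{lemLef}(2) gives $Ta=I_da$ for all $a\in N^{2,0}$, and therefore $\res(\theta\gamma a)=0$ for all $\theta\in T$ and $a\in N^{2,0}$. If $\gamma\in N^{1,1}$, then $\theta\gamma\in N^{0,2}$, and we conclude that $\theta\gamma=0$. So $T\subset I_d$.
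\end{proof}

\section{Harris' conjecture}\label{secHarris}
We first show that a special leaf cannot be moved in $U$ through a family of smooth Hodge loci of complex classes.

\begin{theorem}\label{thmRigid}
Let $Z\subset E$ be a smooth irreducible locally closed subvariety on which $\dim \ker\nu_z$ is constant, and such that $\ker\nu_z\subset T_zZ$ for all $z\in Z$. Suppose that $Z$ contains a special leaf $L$. Then
\[ dp(T_zZ)=dp(T_zL)\]
for general $z\in L$.
\end{theorem}
\begin{proof}
Let $z=(f,\gamma)$ be a point of $L$ such that $\gamma$ is of Lefschetz type. By Theorem~\ref{thmLef} a general point has this property. Put $I=I(z)$, so that $dp(T_zL)=I_d$. We apply Proposition~\ref{prpMain} at $z$ twice, once to $L$ and once to $Z$, and obtain decompositions
\[ \bH|_L=P\oplus N\qquad\mbox{and}\qquad \bH|_Z=\tilde P\oplus \tilde N.\]
By part (5) of that proposition it suffices to show that $\gamma\in \tilde N_z$.

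\smallskip\noindent\emph{Step 1: the normal bundle of $L$ in $Z$.}
In a local flat trivialization of $\bH$, the restriction of $\tau$ to $Z$ is a holomorphic map of constant rank. Its fibres have the same dimension as $L$, and it is constant on $L$. By the constant rank theorem, every $y\in L$ has a neighbourhood in $Z$ of the form $L'\times \Delta$, where $\Delta$ is a ball, $L$ corresponds to $L'\times\{0\}$, and $\tau$ is the composition of the projection to $\Delta$ with an embedding
\[ \bar\tau:\Delta\to \bH_y.\]
On overlaps, the transverse coordinates of two such charts are related by biholomorphisms that locally do not depend on the point of $L$. The bundle $\cT=\nu(TZ|_L)$ equals the constant space $d\bar\tau(T_0\Delta)$ in each chart. So it is a local subsystem of $\bH|_L$.

By Lemma~\ref{lemTangent}, $\cT_z$ is orthogonal to $I_{d-4}$. If $\cT$ contained $P$, then $I_{d-4}$ would lie in $N_z\cap F^2=N^{2,0}$. But $I_{d-4}\neq 0$ because $L$ is special, so this contradicts Proposition~\ref{prpMain}(2). By Proposition~\ref{prpMain}(4) we conclude that $\cT\subset N$.

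\smallskip\noindent\emph{Step 2: near $z$ the map $\tau$ takes values in $N_z$.}
In a chart as above let $\bar\tau_P:\Delta\to P_y$ be the composition of $\bar\tau$ with the projection $P_y\oplus N_y\to P_y$. The order of vanishing $n\in\{0,1,2,\dots,\infty\}$ of $\bar\tau_P$ at $0$ does not depend on the chart and is locally constant in $y$. As $L$ is connected, it is constant.

Suppose that $n$ is finite. The leading Taylor coefficient of $\bar\tau_P$ is a nonzero symmetric $n$-linear map from $T_0\Delta\cong \cT_y$ to $P_y$. Since all lower coefficients vanish, it does not depend on the choice of coordinates on $\Delta$. These maps are locally constant in $y$, so they define a nonzero morphism of local systems $\cT^{\otimes n}\to P$ on $L$. By semisimplicity $\cT$ is a direct summand of $N$, and we obtain a nonzero morphism $N^{\otimes n}\to P$. This contradicts Proposition~\ref{prpMain}(3). Hence $\bar\tau_P=0$.

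\smallskip\noindent\emph{Step 3: passing from $L$ to $Z$.}
On the universal cover of $Z$ the section $\tau$ becomes a holomorphic map to $\bH_z$, which is equivariant for $\pi_1(Z,z)$. The span of its values is therefore the fibre $V_z$ of a local subsystem $V\subset \bH|_Z$, and $\gamma\in V_z$. By Step 2 and analytic continuation, $V_z\subset N_z$.

If $V$ contained $\tilde P$, then we would have $\tilde P^{2,0}\subset N^{2,0}$. This is impossible, since by Proposition~\ref{prpMain}(1) the space $I_{d-1}$ annihilates $N^{2,0}$ but not $\tilde P^{2,0}$. By Proposition~\ref{prpMain}(4) we get $V\subset \tilde N$, and so $\gamma\in \tilde N_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Suppose that there are infinitely many special reduced Hodge loci. Then we can find pairwise distinct ones $M_1,M_2,\dots$ of the same dimension $m$. By Lemma~\ref{lemLeaf}, each $M_i$ is the closure of $p(L_i)$ for a special leaf $L_i$ of dimension $m$.

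The Zariski closure of $\bigcup_i L_i$ in $E$ has finitely many irreducible components, and each of them is the closure of the union of those $L_i$ that it contains. Let $\overline Z$ be a component containing infinitely many $L_i$, and discard the other leaves. The closure $Y$ of $p(\overline Z)$ is irreducible and contains infinitely many $M_i$. Hence $\dim Y>m$.

Choose a smooth dense open subset $Z\subset \overline Z$ on which $\dim\ker\nu_z$ is constant and on which $dp(T_zZ)$ has dimension $\dim Y$. The sets $L_i\cap Z$ have dense union in $Z$, and at each of their points we have $\ker\nu_z=T_zL_i\subset T_zZ$. Both $\ker\nu$ and $TZ$ are algebraic subbundles of $TE|_Z$, so this inclusion holds on all of $Z$. Now apply Theorem~\ref{thmRigid} to a nonempty $L_i\cap Z$. It gives $\dim Y=m$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corVoisin}]
By \cite{VoiCounter}, $\NL_d$ has infinitely many special irreducible components for these $d$. By Theorem~\ref{thmMain} only finitely many of them are reduced Hodge loci. Let $M$ be one of the others, and suppose that a branch of $M$ is a component of $\NL(\gamma)$. If $\NL(\gamma)$ were reduced at some point of this branch, then it would be smooth at a nearby general point of the branch, and $M$ would be a reduced Hodge locus.
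\end{proof}

\begin{proof}[Proof of Corollary~\ref{corPencil}]
By Lemma~\ref{lemLeaf}, a smooth germ $\NL(\gamma)$ of codimension less than $p_g$ is a branch at $f$ of a special reduced Hodge locus. There are finitely many such loci, each has finitely many branches at $f$, and a smooth germ is determined by its support.
\end{proof}

\begin{remark}
That the loci are special is used only in Step 1 of the proof of Theorem~\ref{thmRigid}. The proof gives no explicit bound on the number of special reduced Hodge loci, and it does not determine the degrees in which there are infinitely many nonreduced special components.
\end{remark}

\end{document}
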